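\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\P{\mathbb{P}}
\def\Q{\mathbb{Q}}
\def\K{\mathbf{K}}
\def\cJ{\mathcal{J}}
\def\cO{\mathcal{O}}
\def\fa{\mathfrak{a}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}[1]{\trivlist\item[\hskip\labelsep{\it #1}]}{\hfill$\square$\endtrivlist}

\title{Cell decompositions of semialgebraic sets\\ with singly exponential complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given $s$ polynomials of degree at most $d$ in $n$ variables, we partition $\R^n$ into smooth cells on which their signs are constant. The number of cells, the degrees of the polynomials describing them and the number of arithmetic operations needed to compute them are all bounded by $(sd)^{n^{O(1)}}$. We also prove that there is a partition into singly exponentially many cells, each with a description of size $d^{n^{O(1)}}$, independent of $s$.
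\end{abstract}

\section{Introduction}

Cutting a semialgebraic set into cells is one of the basic constructions of real algebraic geometry. For $s$ polynomials of degree at most $d$ in $n$ variables, cylindrical algebraic decomposition \cite{Col75} does this with complexity $(sd)^{2^{O(n)}}$, and doubly exponential growth is unavoidable for cylindrical decompositions \cite{DH88}. By contrast, sample points, connected components and the elimination of a fixed number of quantifier blocks can all be computed in singly exponential time (see \cite{BPR06}, \cite{Bas14}).

Chazelle, Edelsbrunner, Guibas and Sharir \cite{CEGS91} gave up cylindricity and the adjacency structure of a cell complex. For fixed $n$ and $d$, they obtained $O(s^{2n-2})$ smooth cells, each with a description of size independent of $s$ (see also \cite{Kol04}). However, the degrees in these descriptions, and the running time, remain doubly exponential in $n$. The bounds of \cite{GV95} and \cite{Chi03} for partitions into smooth manifolds of arbitrary topology are also doubly exponential. In singly exponential time, Basu, Pollack and Roy \cite{BPR08} cover a closed and bounded set by contractible sets, but these sets overlap, need not be manifolds and are defined over an infinitesimal extension. To our knowledge, it has remained open whether a cell decomposition can be singly exponential both in the number of cells and in their degrees.

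We answer this question affirmatively. For $I\subset\{1,\dots,n\}$, an \emph{$I$-cell} is the graph in $\R^n$ of a Nash (that is, analytic and semialgebraic) map defined on an open set $U\subset\R^I$ which is semialgebraically homeomorphic to $(0,\infty)^{|I|}$. An $\emptyset$-cell is a point, and a \emph{cell} is an $I$-cell for some $I$. A partition of $\R^n$ is \emph{adapted} to $f_1,\dots,f_s$ if every $f_i$ has constant sign on each part. Then every set defined by a Boolean combination of sign conditions on the $f_i$ is a union of parts.

Our approach is to solve a family of minimization problems in one variable. On a smooth set we take a generically perturbed barrier function and let every point descend along a coordinate curve until it meets a critical point. The critical points form smooth sets of lower dimension, and the points that descend to a cell in one of them, from a given side, form a cell again. Only the end where the descent stops enters the recursion. The construction of \cite{CEGS91} treats a floor and a ceiling together and squares the degrees at each step, whereas here they are multiplied by $2^{O(n)}$. The descent is in the spirit of the unstable manifolds of Morse theory and of the parametrized paths of \cite{BPR08}. Singular sets are reduced to smooth ones by means of multiplier ideals.

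Our main result reads as follows.

\begin{theorem}\label{main}
Let $\K\subset\R$ be a field and let $f_1,\dots,f_s\in\K[x_1,\dots,x_n]$ have degrees at most $d$, with $n,d\ge2$. Algorithm \emph{\texttt{CellDecomposition}} (Section \ref{sec:alg}) is a deterministic procedure that computes a partition of $\R^n$, adapted to $f_1,\dots,f_s$, into at most
$$s^{2n}(n^nd)^{O(n^2)}$$
cells. For each cell $C$ it returns quantifier-free formulas over $\K$ for $C$ and for the graph of a homeomorphism $C\to(0,\infty)^{\dim C}$. The lengths and degrees of these formulas, and the complexity of the algorithm, are bounded by $(sd)^{n^{O(1)}}$.
\end{theorem}

As in \cite{CEGS91}, the description of each cell can be made independent of $s$.

\begin{theorem}\label{bounded}
For $f_1,\dots,f_s$ as above, there is an adapted partition of $\R^n$ into $s^{O(n^2)}d^{n^{O(1)}}$ cells, each defined by a quantifier-free formula with real coefficients whose length and degrees are bounded by $d^{n^{O(1)}}$.
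\end{theorem}

Like the cells of \cite{CEGS91}, ours need not form a complex, so we make no claim about triangulations. Complexity is counted in arithmetic operations. Theorem \ref{bounded} is an existence statement, and its exponent of $s$ is larger than that of \cite{CEGS91}.

Section \ref{sec:prelim} fixes notation and lists the known results we need. Section \ref{sec:descent} decomposes smooth sets, and Section \ref{sec:regular} reduces the general case to them. Section \ref{sec:bounded} contains the additional partition needed for Theorem \ref{bounded}. Section \ref{sec:alg} gives the algorithms and proves both theorems.

\section{Notation and preliminaries}\label{sec:prelim}

We write $\pi_I:\R^n\to\R^I$ for the coordinate projection and $Z(F)\subset\C^n$ for the zero set of a family $F$ of polynomials. For $Y\subset\C^n$, $\overline Y$ is its Zariski closure and $\mathcal I(Y)_{\le m}$ is the space of polynomials of degree at most $m$ vanishing on $Y$.

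\subsection{Algorithms and complexity}

The \emph{complexity} of an algorithm counts arithmetic operations and comparisons in $\K$. The \emph{size} of a formula, or of a list of polynomials, is the maximum of its length and its degrees. A procedure is \emph{efficient} if, on inputs of size at most $\Lambda\ge2$ in $n^{O(1)}$ variables, its complexity and the size of its output are $\Lambda^{n^{O(1)}}$. Composing a \emph{bounded} number of efficient procedures gives an efficient one. Our recursions have depth up to $n$, so we will bound the sizes of their inputs separately.

We use the following facts.
\begin{itemize}
\item[(F1)] The realizable sign conditions of $s$ polynomials of degree at most $d$ in $n$ variables have $(O(sd))^n$ semialgebraically connected components in all. One can efficiently list these sign conditions, compute a real univariate representation of a point in each, and compute formulas for the components \cite[Chapters 7, 13, 16]{BPR06}. This holds over every real closed field.
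\item[(F2)] Elimination of a bounded number of quantifier blocks is efficient \cite[Theorem 14.16]{BPR06}.
\item[(F3)] If $F$ has degrees at most $\delta$, then $Z(F)$ has at most $\delta^n$ irreducible components, and every union of them is defined by polynomials of degree at most $\delta^n$ \cite{Hei83}.
\item[(F4)] Equations for the equidimensional components of $Z(F)$ can be computed efficiently \cite{GH91}.
\end{itemize}
We also use Thom's lemma \cite[Chapter 5]{BPR06}: a sign condition on a family of univariate polynomials closed under differentiation defines the empty set, a point or an open interval.

\subsection{Regular pieces}

A \emph{regular piece} of dimension $k=n-c$ is a possibly empty set
$$M=\{x\in\R^n\mid g_1=\dots=g_c=0,\ h_1>0,\dots,h_m>0\},$$
given with its defining polynomials, such that the Jacobian matrix of $g=(g_1,\dots,g_c)$ has rank $c$ on $M$. Its \emph{weight} is
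$$w=n+\sum_l(1+\deg g_l)+\sum_l(1+\deg h_l).$$
For $|I|=k$, let $\mu_I=\det(\partial g_l/\partial x_j)_{l\le c,\,j\notin I}$, with $\mu_I=1$ if $c=0$. The map $\pi_I|_M$ is a local diffeomorphism exactly where $\mu_I\ne0$. We say that $M$ is \emph{framed by $I$} if $\mu_I$ has no zero on $M$.

\subsection{Multiplier ideals}\label{sec:mult}

Let $\fa\ne0$ be an ideal sheaf on $\P^n_\C$, and let $\nu:X\to\P^n$ be a log resolution of $\fa$. Write $\fa\cO_X=\cO_X(-\sum r_EE)$ and $K_{X/\P^n}=\sum k_EE$. For a rational number $t>0$, the multiplier ideal $\cJ(\fa^t)$ consists of the local functions $h$ such that $\mathrm{ord}_E\,h\ge\lfloor tr_E\rfloor-k_E$ for every $E$.

Suppose that $\fa(\delta)$ is globally generated. Nadel's vanishing theorem \cite[Section 9.4]{Laz04} gives $H^i(\P^n,\cJ(\fa^t)(l))=0$ for $i>0$ and $l+n+1>t\delta$. By Castelnuovo--Mumford regularity \cite[Section 1.8]{Laz04}, it follows that
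\begin{equation}\label{nadel}
\cJ(\fa^t)(m)\ \hbox{ is globally generated for every integer } m\ge t\delta.
\end{equation}

\section{The descent}\label{sec:descent}

\subsection{Defining the descent}

We first reduce to framed pieces. Cutting along the zero sets of the minors could create singularities, so we cut along regular levels of their ratios.

\begin{lemma}\label{split}
Let $M$ be a regular piece of dimension $k\ge1$ and weight $w$, and let $L\subset\{1,\dots,n\}$ be such that $\pi_L|_M$ is an immersion. Then $M$ is a disjoint union of at most $2^n$ regular pieces of dimension $k$, each framed by a subset of $L$, and at most $2^n$ regular pieces of dimension $k-1$. All of them have weight at most $2^{n+2}w$.
\end{lemma}

\begin{proof}{Proof.}
List the minors $\mu_I$ with $I\subset L$ as $\mu_1,\dots,\mu_r$, and put $S_l=\mu_l^2+\dots+\mu_r^2$. By hypothesis, $S_1>0$ on $M_1=M$.

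Suppose that $l<r$ and that $M_l$ is an open subset of $M$ on which $S_l>0$. The function $\mu_l^2/S_l$ has finitely many critical values on $M_l$. Choose a regular value $\theta_l\in(0,1)\cap\Q$, and split $M_l$ according to the sign of $\mu_l^2-\theta_lS_l$. On the positive part, $\mu_l\ne0$. The zero part is a regular piece of dimension $k-1$. On the negative part, which we call $M_{l+1}$, we have $S_{l+1}>(1-\theta_l)S_l>0$. Finally, $\mu_r\ne0$ on $M_r$.

Each piece has at most $2^n$ new defining polynomials, of degree at most $2w$.
\end{proof}

Now let $P=\{g=0,\ h_1>0,\dots,h_m>0\}$ be a regular piece of dimension $k\ge1$ and weight $w$, framed by $I$. Fix $i\in I$ and put $J=I\setminus\{i\}$. We use the following notation.
\begin{itemize}
\item $\xi$ is the analytic vector field on $P$ with $\xi x_i=1$ and $\xi x_j=0$ for $j\in J$, and $\Phi_\tau$ is its flow. Its \emph{trajectories} are the connected components of the fibers of $\pi_J|_P$. Each is closed in $P$ and is parametrized by $x_i$ over an open interval.
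\item For $a\in\R^{k+1}$, the \emph{barrier function} is
$$\rho=(1+\|x\|^2)^{n+1}+\sum_{l=1}^m\frac1{h_l}+\sum_{r=1}^{k+1}a_rx_i^r .$$
Since $k+1<2n+2$, its sublevel sets in $P$ are compact.
\item $\Gamma=\{x\in P\mid\xi\rho=0\}$.
\item For $1\le j\le k$ and $\sigma=\pm1$,
$$A_j^\sigma=\{x\in P\mid \xi\rho=\dots=\xi^j\rho=0,\ \sigma\,\xi^{j+1}\rho>0\}.$$
\end{itemize}
We call $a$ \emph{generic} if $0$ is a regular value of $(\xi\rho,\dots,\xi^j\rho):P\to\R^j$ for every $1\le j\le k+1$.

\begin{lemma}\label{generic}
The non-generic $a$ form a semialgebraic set with empty interior. For generic $a$, the set $\Gamma$ is the disjoint union of the $A_j^\sigma$. Each $A_j^\sigma$ is a regular piece of dimension $k-j$ and weight $O(n^2w)$, on which $\pi_J$ is an immersion.
\end{lemma}

\begin{proof}{Proof.}
The matrix $(\partial(\xi^l\rho)/\partial a_r)_{1\le l,r\le j}$ is triangular with diagonal entries $l!$. Hence $(x,a)\mapsto(\xi\rho,\dots,\xi^j\rho)$ is a submersion, and the first assertion follows from the parametric form of Sard's theorem. For $j=k+1>\dim P$, regularity means that there are no zeros. This gives the partition of $\Gamma$.

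Put $Q=\mu_Ih_1\cdots h_m$, which has degree at most $w$ and no zero on $P$. By Cramer's rule, $\xi=\eta/Q$ for a polynomial vector field $\eta$ of degree at most $w$. Also, $\rho=p_0/Q$ with $\deg p_0\le4w$. Therefore $\xi^j\rho=p_j/Q^{2j+1}$, where
$$p_{j+1}=Q\,\eta(p_j)-(2j+1)\,p_j\,\eta(Q),\qquad \deg p_j\le(2j+4)w.$$
The set $A_j^\sigma$ is defined inside $P$ by $p_1=\dots=p_j=0$ and $\sigma Qp_{j+1}>0$. By genericity, $(g,p_1,\dots,p_j)$ has maximal rank on it. This proves that it is a regular piece of the stated weight.

The kernel of the differential of $\pi_J|_P$ is spanned by $\xi$. Since $\xi^j\rho$ vanishes on $A_j^\sigma$ and $\xi(\xi^j\rho)$ does not, $\xi$ is nowhere tangent to $A_j^\sigma$.
\end{proof}

\subsection{Geometric properties}

From now on $a$ is generic, so $\Gamma$ meets each trajectory in a discrete set. For $b\in\Gamma$ and $e=\pm1$, let $\gamma(b,e)$ be the open arc of trajectory that leaves $b$ in the direction $e\xi$ and ends at the next point of $\Gamma$, or runs to the end of the trajectory if there is no such point. The relation
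$$D_e=\{(b,x)\mid b\in\Gamma,\ x\in\gamma(b,e)\}$$
is semialgebraic (see Proposition \ref{conn}, whose proof is independent of this section). We say that $e$ is \emph{ascending} on $A_j^\sigma$ if $\sigma e^{j+1}=1$.

\begin{lemma}\label{arcs}
The set $P\setminus\Gamma$ is the disjoint union of the arcs $\gamma(b,e)$, where $b\in A_j^\sigma$ for some $(j,\sigma)$ and $e$ is ascending on $A_j^\sigma$.
\end{lemma}

\begin{proof}{Proof.}
Removing $\Gamma$ cuts each trajectory into open arcs on which $\rho$ is strictly monotone. The sublevel sets of $\rho$ are compact and trajectories are closed in $P$, so $\rho\to+\infty$ at both ends of a trajectory. Hence the end of an arc toward which $\rho$ decreases is a point $b\in\Gamma$. Thus each arc equals $\gamma(b,e)$ for exactly one pair $(b,e)$ such that $\rho$ increases away from $b$.

For $b\in A_j^\sigma$ and small $\tau>0$, the sign of $\rho(\Phi_{e\tau}(b))-\rho(b)$ is $\sigma e^{j+1}$. So these pairs are exactly the ascending ones.
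\end{proof}

The length of $\gamma(b,e)$ need not depend continuously on $b$. The next proposition shows that this causes no difficulty, so the far ends of the arcs never have to be decomposed.

\begin{proposition}\label{sweep}
Let $C\subset A_j^\sigma$ be an $I'$-cell with $I'\subset J$, and let $e=\pm1$. Then $C^e=\bigcup_{b\in C}\gamma(b,e)$ is an $(I'\cup\{i\})$-cell.
\end{proposition}

\begin{proof}{Proof.}
Let $U=\pi_{I'}(C)$ and let $\varphi:U\to C$ be the inverse of $\pi_{I'}$. Let $\Omega\subset U\times[0,\infty)$ be the set of pairs $(u,\tau)$ such that, for all $0<\tau'\le\tau$, the point $\Phi_{e\tau'}(\varphi(u))$ is defined and lies outside $\Gamma$. This set is semialgebraic, and its fiber over $u$ is an interval $[0,\ell(u))$ with $0<\ell(u)\le\infty$.

We claim that $\Omega$ is open in $U\times[0,\infty)$. The function $\xi\rho$ vanishes along the flow to order exactly $j$ at \emph{every} point of $C$. So, on the open set where the flow is defined, Taylor's formula gives
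$$(\xi\rho)(\Phi_{e\tau}(\varphi(u)))=\tau^jG(u,\tau),$$
with $G$ continuous and $G(u,0)\ne0$. A pair $(u,\tau)$ belongs to $\Omega$ exactly when $G$ is defined and nonzero on the compact segment $\{u\}\times[0,\tau]$. This condition is open.

Let $\Omega^+=\Omega\cap\{\tau>0\}$. The map $\Psi(u,\tau)=\Phi_{e\tau}(\varphi(u))$ is analytic and sends $\Omega^+$ onto $C^e$. Since $I'\subset J$, the coordinates in $I'$ are constant along the flow, and therefore
$$\pi_{I'\cup\{i\}}(\Psi(u,\tau))=(u,\ \varphi_i(u)+e\tau).$$
The right-hand side is a Nash diffeomorphism of $U\times\R$. Hence $C^e$ is the graph of an analytic map over an open set semialgebraically homeomorphic to $\Omega^+$. This map is Nash because $C^e$ is semialgebraic.

It remains to straighten $\Omega^+$. Let $\Sigma=(U\times[0,\infty))\setminus\Omega$, and define on $\Omega$
\begin{equation}\label{psi}
\kappa(u,\tau)=\min\{1,\mathrm{dist}((u,\tau),\Sigma)\},\qquad \psi(u,\tau)=\frac{\tau}{\kappa(u,\tau)},
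\end{equation}
with $\kappa=1$ if $\Sigma$ is empty. The function $\kappa$ is continuous, and it is positive because $\Omega$ is open. It is non-increasing in $\tau$, because increasing $\tau$ maps $\Sigma$ into itself. If $\ell(u)<\infty$, it tends to $0$ as $\tau\to\ell(u)$. So $\psi(u,\cdot)$ is an increasing bijection from $(0,\ell(u))$ onto $(0,\infty)$. Thus $(u,\tau)\mapsto(u,\psi(u,\tau))$ is a continuous semialgebraic bijection $\Omega^+\to U\times(0,\infty)$. By invariance of domain, it is a homeomorphism.
\end{proof}

The hypothesis $I'\subset J$ prevents $C^e$ from crossing itself. To keep it available in the induction, we prescribe which coordinates may be used.

\begin{corollary}\label{smoothcase}
Let $M$ be a regular piece of weight $w$ such that $\pi_L|_M$ is an immersion. Then $M$ has a partition into at most $2^{O(n^3)}w^n$ cells, each of which is an $I$-cell for some $I\subset L$.
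\end{corollary}

\begin{proof}{Proof.}
We use induction on $k=\dim M$. If $k=0$, then $M$ consists of at most $w^n$ points. If $k\ge1$, apply Lemma \ref{split}. The pieces of dimension $k-1$ are covered by the induction hypothesis, with the same $L$.

Let $P$ be a piece framed by $I\subset L$. By Lemma \ref{generic}, the induction hypothesis applies to each $A_j^\sigma$ with $J$ in place of $L$. By Lemma \ref{arcs}, the resulting cells $C$, together with the sets $C^e$ for ascending $e$, partition $P$. By Proposition \ref{sweep}, these sets are cells of the required form.

At each step there are $2^{O(n)}$ recursive calls, the dimension drops and the weight is multiplied by $2^{O(n)}$. Each cell returned by a call gives at most three cells. So all weights are at most $2^{O(n^2)}w$, and the bound follows.
\end{proof}

\section{A partition into regular pieces}\label{sec:regular}

Passing to the singular locus of a variety requires equations that are reduced at its generic points. The equations produced by elimination can have degree $\delta^n$, which is too large to iterate. The following lemma gives much smaller degrees on at least one component. Its proof follows the use of vanishing theorems for degree bounds in \cite{EV83} and \cite{EL99}.

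\begin{lemma}\label{local}
Let $F\subset\C[x_1,\dots,x_n]$ have degrees at most $\delta$. Let $T$ be a non-empty union of irreducible components of $Z(F)$, all of codimension $c\ge1$. Then there are $g_1,\dots,g_c\in\mathcal I(T)_{\le c\delta}$ whose Jacobian matrix has rank $c$ at some point of $T$.
\end{lemma}

\begin{proof}{Proof.}
Let $\fa$ be the ideal sheaf on $\P^n$ generated by the homogenizations of $F$ in degree $\delta$. We use the notation of Section \ref{sec:mult} and identify each component $W$ of $T$ with its projective closure. Choose $\nu$ so that it dominates the blow-up of every $W$. Put
$$t_W=\min\{(k_E+1)/r_E\mid\nu(E)=W\}.$$
The divisor given by the blow-up of $W$ has $k_E=c-1$ and $r_E\ge1$. Hence $t_W\le c$.

Since $W$ is a component of the zero set of $\fa$, the only divisors that impose conditions on $\cJ(\fa^{t_W})$ at the generic point of $W$ are those with $\nu(E)=W$. For all of them $\lfloor t_Wr_E\rfloor-k_E\le1$, with equality for at least one. A function has positive order along such a divisor exactly when it vanishes on $W$. So the stalk of $\cJ(\fa^{t_W})$ at the generic point of $W$ is the maximal ideal.

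Choose $W_0$ for which $t=t_{W_0}$ is largest. For every $W$ we have $\cJ(\fa^t)\subset\cJ(\fa^{t_W})$, so all sections of $\cJ(\fa^t)$ vanish on $T$. By (\ref{nadel}), $\cJ(\fa^t)(c\delta)$ is globally generated. Hence $c$ of its global sections generate the maximal ideal of the regular local ring of $\P^n$ along $W_0$. Their differentials are independent at a general point of $W_0$.
\end{proof}

A \emph{presentation of degree $\delta$} of a set $Y\subset\C^n$ is an expression $Y=Z(F)\setminus B$. Here $F\subset\K[x]$ has degrees at most $\delta$, and $B$ is a finite union of \emph{removed varieties}, each given by equations over $\K$. The presentation is \emph{regular} if $F$ consists of $c$ polynomials whose Jacobian matrix has rank $c$ on $Y$.

\begin{proposition}\label{peel}
Let $Y=Z(F)\setminus B$ have a presentation of degree $\delta$ and dimension $k<n$. Then $Y$ is a disjoint union of
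\begin{itemize}
\item at most $\delta^n$ sets with regular presentations of degree $n\delta$, and
\item at most $\delta^n+1$ sets of dimension less than $k$ with presentations of degree $n^2\delta$.
\end{itemize}
Each presentation removes $B$ and at most two more varieties, defined in degree $(n\delta)^n$.
\end{proposition}

\begin{proof}{Proof.}
Put $c=n-k$ and $Y_0=Y$. Suppose that $Y_l=Z(F,\mu_0,\dots,\mu_{l-1})\setminus B$ has dimension $k$. Let $T_l$ be the union of the $k$-dimensional components of $\overline{Y_l}$. These are components of $\overline Y$, and hence of $Z(F)$. We apply Lemma \ref{local} to $T_l$ and the \emph{original} family $F$.

Since $T_l$ is defined over $\K$, the space $\mathcal I(T_l)_{\le c\delta}$ has a basis over $\K$. By multilinearity, there are $c$ basis elements $g=(g_1,\dots,g_c)$ with a maximal Jacobian minor $\mu_l$ that does not vanish identically on $T_l$. Note that $\deg\mu_l\le n^2\delta$. Then $Y_l$ is the disjoint union of
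$$Y_{l+1}=Y_l\cap Z(\mu_l),\qquad G_l=T_l\setminus(B\cup Z(\mu_l)),\qquad R_l=Y_l\setminus(T_l\cup Z(\mu_l)).$$
The set $R_l$ has dimension less than $k$, and the formula above is a presentation of it.

At a point where $\mu_l\ne0$, the variety $Z(g)$ is smooth of dimension $k$, so just one of its components passes through the point. As $T_l\subset Z(g)$ has pure dimension $k$, the point lies in $T_l$ exactly when that component does. Therefore
$$G_l=Z(g)\setminus\big(B\cup Z(\mu_l)\cup\overline{Z(g)\setminus T_l}\,\big),$$
which is a regular presentation. The degrees of the removed varieties are bounded by (F3).

Finally, $T_{l+1}$ has fewer components than $T_l$. So $\dim Y_l<k$ after at most $\delta^n$ rounds.
\end{proof}

\begin{corollary}\label{pieces}
If $F\subset\K[x]$ has degrees at most $d$, then $Z(F)\cap\R^n$ is a disjoint union of $(n^nd)^{O(n^2)}$ regular pieces of weight $(n^nd)^{O(n)}$.
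\end{corollary}

\begin{proof}{Proof.}
If $Z(F)=\C^n$, there is nothing to prove. Otherwise, apply Proposition \ref{peel} recursively. The depth is at most $n$, so all presentations have degree at most $n^{2n}d$ and at most $2n$ removed varieties. The real points of a regularly presented set form a regular piece: for each removed variety, require the sum of the squares of its equations to be positive.
\end{proof}

\section{Pieces with short descriptions}\label{sec:bounded}

This section is needed only for Theorem \ref{bounded}. We first prove a partition lemma for hypersurfaces. It plays the role of the theorem of Guth \cite{Gut15}, with explicit dependence on $n$. The proof puts a family of subspaces in nearly isotropic position, as in \cite{For02} and \cite{BCCT08}. Isotropic position was used for point location among hyperplanes in \cite{KLM18}.

\begin{lemma}\label{cutting}
Let $m\ge2$, let $r$ be a positive multiple of $m^n$, and put $N=(md)^n$. Let $q_1,\dots,q_r$ be polynomials over a real closed field, of degree at most $d$ in each variable, whose $r(d+1)^n$ coefficients are algebraically independent over $\Q$. Then there is a family $\mathcal Q$ of at most $5N^3$ polynomials of degree at most $nmd$ such that the realization of each sign condition on $\mathcal Q$ meets at most $3nr/m$ of the hypersurfaces $\{q_l=0\}$.
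\end{lemma}

\begin{proof}{Proof.}
Let $V$ and $V'$ be the spaces of polynomials of degree less than $md$ and less than $(m-1)d$, respectively, in each variable. Their dimensions are $N$ and $N'=(1-1/m)^nN$. For a tuple $q=(q_1,\dots,q_r)$ put
$$\omega(q)=\bigotimes_{l=1}^r\ \bigwedge_{x^\alpha\in V'}q_lx^\alpha\ \in\ \Big(\bigwedge\nolimits^{N'}V\Big)^{\otimes r}.$$
Given an inner product on $V$, let $\Pi_l$ be the orthogonal projection onto $q_lV'$. For a self-adjoint operator $A$,
\begin{equation}\label{moment}
\frac{d}{dt}\Big|_{t=0}\log\|e^{tA}\omega(q)\|=\sum_l\mathrm{tr}(A\Pi_l).
\end{equation}

We first consider one special tuple. Identify $V$ with the functions on the grid $\{1,\dots,md\}^n$, with the standard inner product. Split $\{1,\dots,md\}$ into $m$ blocks of $d$ elements, and let $p_1,\dots,p_m$ be the monic polynomials having these blocks as roots. Take each of the $m^n$ products $p_{l_1}(x_1)\cdots p_{l_n}(x_n)$ exactly $r/m^n$ times. For each product $q_l$, the space $q_lV'$ consists of the functions supported where $q_l\ne0$. Hence $\sum_l\Pi_l=r(N'/N)\,\mathrm{Id}$.

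By (\ref{moment}), this $\omega(q)$ is a critical point of the norm on its $\mathrm{SL}(V_\C)$-orbit. By the Kempf--Ness theorem \cite{KN79}, it has minimal norm in that orbit. So $0$ is not in the closure of the orbit, and some homogeneous invariant polynomial $\Theta$ of positive degree does not vanish at $\omega(q)$. We may take $\Theta$ with rational coefficients.

Thus $\Theta(\omega(q))$ is a nonzero polynomial over $\Q$ in the coefficients of $q$, and it does not vanish at the tuple in the statement. By the Tarski--Seidenberg principle, it suffices to prove the conclusion for \emph{real} tuples with $\Theta(\omega(q))\ne0$.

For such a tuple, invariance of $\Theta$ shows that $T\mapsto\log\|T\omega(q)\|$ is bounded below on $\mathrm{SL}(V)$. Its gradient for a right-invariant metric therefore takes arbitrarily small values, since this metric is complete. Choose $T$ where the gradient is small, and pull back the inner product by $T$. By (\ref{moment}) and $N'/N\ge1-n/m$, we obtain an inner product for which
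\begin{equation}\label{frame}
\frac1r\sum_l\|\Pi_lv\|^2\ge\Big(1-\frac{2n}m\Big)\|v\|^2\qquad\hbox{for all }v\in V.
\end{equation}

Let $e_1,\dots,e_N$ be an orthonormal basis of $V$. The nonzero vector $E(x)=\sum_\alpha e_\alpha(x)e_\alpha$ represents evaluation at $x$. Hence $q_l(x)=0$ implies $\Pi_lE(x)=0$. Let $\mathcal Q$ consist of the polynomials $2Ne_\beta-je_\alpha$ with $1\le\alpha,\beta\le N$ and $j\in\mathbb Z$, $|j|\le2N$.

On the realization $X$ of a sign condition on $\mathcal Q$, one fixed index $\alpha$ maximizes $|e_\alpha(x)|$. Each coordinate of $v(x)=E(x)/e_\alpha(x)$ varies on $X$ by at most $1/(2N)$. Fix $y\in X$. If $q_l$ vanishes at some $x\in X$, then
$$\|\Pi_lv(y)\|\le\|v(y)-v(x)\|\le\tfrac12\le\tfrac12\|v(y)\|.$$
By (\ref{frame}), this happens for at most $\frac43\cdot\frac{2nr}m\le\frac{3nr}m$ indices $l$.
\end{proof}

\begin{proposition}\label{short}
There is a partition of $\R^n$, adapted to $f_1,\dots,f_s$, into $(snd)^{O(n^2)}$ sets, each defined by a quantifier-free real formula of size $d^{n^{O(1)}}$.
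\end{proposition}

\begin{proof}{Proof.}
{\sc Step 1.} We perturb the polynomials. Take a real closed field $\mathrm R\supset\R$ containing an infinitesimal $\varepsilon>0$, and elements $\eta^\pm_{l,\alpha}$ that are infinitesimal and algebraically independent over $\R(\varepsilon)$. Put
$$f_l^\pm=f_l\pm\varepsilon+\sum_{\alpha\in\{0,\dots,d\}^n}\eta^\pm_{l,\alpha}x^\alpha.$$
At a point of $\R^n$, the signs of $f_l^+$ and $f_l^-$ determine the sign of $f_l$.

{\sc Step 2.} We partition $\mathrm R^n$. Let $m=(4nd)^2$. We build a tree of sets, each with a list of \emph{active} polynomials $f_l^\pm$, so that the inactive ones have constant sign on the set. The root is $\mathrm R^n$, with all $2s$ polynomials active.

If a node has $r>m^{n+1}$ active polynomials, set aside fewer than $m^n$ of them and apply Lemma \ref{cutting} to the rest. Intersect the node with the semialgebraically connected components of the sign conditions on $\mathcal Q$. By (F1), there are $m^{O(n^2)}$ of these. On each child we keep active the polynomials set aside and those that vanish somewhere on the component. At most $(3n+1)r/m\le r/\sqrt m$ remain. If $r\le m^{n+1}$, split the node by the signs of its active polynomials and stop.

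The tree has depth at most $2\log(2s)/\log m+1$, and so it has $(sm)^{O(n^2)}$ leaves. Put $\lambda=\log_2(4s)$. By (F1), each leaf is an intersection of at most $\lambda$ sets of size at most $\Lambda=d^{n^{O(1)}}$.

{\sc Step 3.} We intersect the leaves with $\R^n$. Let $N_1=\binom{\Lambda+n}{n}$. The real span of the coefficients of a polynomial over $\mathrm R$ has a positive basis $c_1,c_2,\dots$ with each $c_{j+1}/c_j$ infinitesimal. To find it, take an element of the largest order of magnitude, subtract real multiples of it from the others, and repeat.

A polynomial of degree at most $\Lambda$ is therefore a sum $\sum_jc_jp_j$ with at most $N_1$ real polynomials $p_j$ of degree at most $\Lambda$. Its sign at a real point is the first nonzero sign among the $p_j$. So we obtain an adapted partition of $\R^n$. Each part has a real formula of size at most $\Lambda_1\lambda$ and degree at most $\Lambda$, where $N_1\le\Lambda_1=d^{n^{O(1)}}$.

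{\sc Step 4.} We remove the factor $\lambda$. If $\lambda\le\Lambda_1^4$, we are done. Otherwise, fix a part $X$ and view its polynomials as linear forms on $\R^{N_1}$, by means of the map $x\mapsto(x^\alpha)_{|\alpha|\le\Lambda}$. Together with the coordinate forms, they define at most $\lambda^2$ hyperplanes. These cut $\R^{N_1}$ into a fan of pointed cones with at most $2\lambda^{2N_1}$ rays.

Triangulate the fan without adding rays. Since $N_1^2\le\sqrt\lambda$, the number of relatively open simplicial cones is $2^{O(N_1^2\log\lambda)}=s^{O(1)}$. Each is defined by $N_1$ linear sign conditions. Its preimage in $\R^n$ is thus defined by $N_1$ polynomials of degree at most $\Lambda$, and is either contained in $X$ or disjoint from it. Replace $X$ by the preimages it contains.
\end{proof}

\section{The algorithm}\label{sec:alg}

We now make Sections \ref{sec:descent} and \ref{sec:regular} effective, using three subroutines. The first computes the partition of Corollary \ref{pieces}.

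\bigskip
\noindent\textbf{Algorithm} \texttt{RegularPieces}

\smallskip
\noindent INPUT: A family $F\subset\K[x]$ of at most $s$ polynomials of degree at most $d$.

\noindent OUTPUT: A partition of $Z(F)\cap\R^n$ into regular pieces.

\smallskip
\noindent If all the polynomials in $F$ are zero, return $\R^n$. Otherwise, start from $Y=Z(F)$ and perform the rounds of Proposition \ref{peel}:
\begin{enumerate}
\item Compute equations for $\overline{Y_l}$ and $T_l$, and a basis of $\mathcal I(T_l)_{\le c\delta}$.
\item Search the $c$-tuples of basis elements, and their minors, for $g$ and $\mu_l$.
\item Compute $\overline{Z(g)\setminus T_l}$ and output $G_l\cap\R^n$.
\item Recurse on the non-empty $R_l$, and on the last $Y_l$ if it is non-empty.
\end{enumerate}

\begin{proposition}\label{algpieces}
Algorithm \emph{\texttt{RegularPieces}} has complexity $(sd)^{n^{O(1)}}$.
\end{proposition}

\begin{proof}{Proof.}
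We first show how to compute $\mathcal I(Y)_{\le m}$ efficiently from $m$ and a presentation of $Y$. Start with the space $H$ of all polynomials over $\K$ of degree at most $m$. Using (F1) in $\C^n=\R^{2n}$, test whether some basis element $q$ of $H$ is nonzero at a point of $Y$. If so, we obtain such a point in the form $v(u_0)$, where $u_0$ is a root of a square-free $p\in\K[u]$ and $v\in\K(\sqrt{-1})[u]^n$.

By gcd computations, replace $p$ by the factor whose roots $u$ are exactly those with $v(u)\in Y$. Then impose on $f\in H$ the $\K$-linear conditions $f(v(u))\equiv0\bmod p$. They exclude $q$ and hold for every polynomial vanishing on $Y$. The process stops after at most $\binom{m+n}{n}$ steps.

By (F3), this procedure computes the closures in Steps 1 and 3. By (F4) we obtain $T_l$, and the same procedure gives equations for it of degree at most $\delta^n$. Step 2 consists of singly exponentially many applications of (F1).

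By Proposition \ref{peel} and the proof of Corollary \ref{pieces}, the number of rounds in the whole recursion and the sizes of all presentations are $(sd)^{n^{O(1)}}$. Each round is efficient in the size of its presentation.
\end{proof}

The second subroutine follows curves in a family. It will give the relations $D_e$.

\bigskip
\noindent\textbf{Algorithm} \texttt{FiberComponents}

\smallskip
\noindent INPUT: A formula for a set $X\subset\R^n$, with coordinates split as $(y,t,z)$ and $t\in\R$, such that the projection to $(y,t)$ has finite fibers on $X$.

\noindent OUTPUT: A formula saying that two points lie in the same connected component of the same fiber $X_y$.
\begin{enumerate}
\item For each coordinate $z_j$, compute the projection of $X$ to $(y,t,z_j)$, and close the polynomials describing it under $\partial/\partial z_j$. Split $X$ by the signs of all these polynomials. Each part is the graph of a map $\zeta$ on a set of pairs $(y,t)$.
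\item For each $\zeta$, compute its domain and the set of pairs $(y,t)$ at which $\zeta(y,\cdot)$ is discontinuous. Close the polynomials describing these sets under $\partial/\partial t$, and split the graph by their signs. Call the resulting sets $X^1,\dots,X^r$.
\item For all $\alpha,\beta$, compute the set of $y$ such that the closure of $X^\alpha_y$ meets $X^\beta_y$.
\item For each realizable sign condition on the polynomials of Step 3, compute the components of the corresponding undirected adjacency graph on $\{1,\dots,r\}$. Return the resulting disjunction.
\end{enumerate}

\begin{proposition}\label{conn}
Algorithm \emph{\texttt{FiberComponents}} is correct and efficient. In particular, formulas for the relations $D_e$ can be computed efficiently from $P$ and $a$.
\end{proposition}

\begin{proof}{Proof.}
{\sc Step 1.} Fix $(y,t)$. By Thom's lemma, the values of $z_j$ with prescribed signs form a point or an open interval. If one of them occurs in $X$, then all do. Finiteness of the fibers excludes the interval, so each part is a graph.

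{\sc Step 2.} Fix $y$. By Thom's lemma, each non-empty part of the domain is a point or an open interval. A semialgebraic function of one variable has finitely many discontinuities, so $\zeta(y,\cdot)$ is continuous on each of these intervals. Hence every $X^\alpha_y$ is empty or connected.

{\sc Steps 3 and 4.} The components of a finite union of connected sets are determined by which of the sets meet the closures of which others. These data are constant on each sign condition of Step 4.

Each of the four steps consists of singly exponentially many independent applications of (F1), (F2) or a graph search. So the algorithm is efficient.

Finally, take $X=P\setminus\Gamma$, $y=\pi_J(x)$ and $t=x_i$. Then $(b,x)\in D_e$ exactly when $b\in\Gamma$, $e(x_i-b_i)>0$, and $b$ is in the closure of the component of $x$ in its fiber. One more application of (F2) gives $D_e$.
\end{proof}

The third subroutine carries out Corollary \ref{smoothcase}. Eliminating quantifiers from the description of a cell at every level of the recursion would make its size doubly exponential. We therefore store a cell as a \emph{chain} $(\beta,D^1,\dots,D^l)$ with $l\le n$. Here $\beta$ defines one point and each $D^r$ is one of the relations $D_e$. The chain represents the set of all $b_l$ such that
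\begin{equation}\label{chain}
\exists\, b_0,\dots,b_{l-1}\quad \beta(b_0)\wedge D^1(b_0,b_1)\wedge\dots\wedge D^l(b_{l-1},b_l).
\end{equation}

\noindent\textbf{Algorithm} \texttt{Descent}

\smallskip
\noindent INPUT: A regular piece $M$ of weight $w$, and a set $L$ such that $\pi_L|_M$ is an immersion.

\noindent OUTPUT: Chains representing the cells of a partition of $M$.
\begin{enumerate}
\item If $M$ has dimension $0$, return a formula for each of its points.
\item Otherwise, find the values $\theta_l$ and split $M$ as in Lemma \ref{split}. Call \texttt{Descent} with $L$ on the pieces of lower dimension, and output the results.
\item For each framed piece $P$, choose $i$, find a generic $a\in\Q^{k+1}$, and compute the $A_j^\sigma$ and $D_{\pm1}$.
\item Call \texttt{Descent} with $J$ on each $A_j^\sigma$. Output each chain obtained, together with its extension by $D_e$ for each ascending $e$.
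\end{enumerate}

\begin{proposition}\label{algdescent}
Algorithm \emph{\texttt{Descent}} has complexity $w^{n^{O(1)}}$. Within the same bound, one can compute quantifier-free formulas for all its cells and for their homeomorphisms onto open orthants.
\end{proposition}

\begin{proof}{Proof.}
By the proof of Corollary \ref{smoothcase}, there are $2^{O(n^2)}$ calls, all on pieces of weight at most $2^{O(n^2)}w$. It is enough to show that the work on a single piece is efficient.

Step 1 is an application of (F1). In Steps 2 and 3, the unsuitable values of $\theta_l$ or of $a$ are defined by an existential formula expressing a drop in the rank of a Jacobian matrix. They form a set with empty interior. After eliminating quantifiers, this set lies in the zero set of the product of the nonzero polynomials that occur. A rational grid whose side exceeds the degree of this product contains a suitable value, and we find one by evaluation. The chosen values do not affect any of the degree bounds. The relations $D_e$ are given by Proposition \ref{conn}. They depend only on $P$, $i$ and $a$, and not on the cells.

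Formula (\ref{chain}) has size $w^{n^{O(1)}}$ and one block of at most $n^2$ quantified variables. A single application of (F2) therefore gives a formula for each cell.

Let $C_r$ be the cell represented by $(\beta,D^1,\dots,D^r)$. From $C_{r-1}$ and $D^r$, the function in (\ref{psi}) is defined with a bounded number of quantifier blocks. Regard it as a function $\psi_r$ on $C_r$ and compute its graph by (F2). By the proof of Proposition \ref{sweep}, the map $b_r\mapsto(b_{r-1},\psi_r(b_r))$ is a homeomorphism $C_r\to C_{r-1}\times(0,\infty)$. Hence
$$b_l\longmapsto(\psi_1(b_1),\dots,\psi_l(b_l))$$
is a homeomorphism $C_l\to(0,\infty)^l$. Its graph is defined by adding the graphs of the $\psi_r$ to (\ref{chain}), and one more application of (F2) finishes the computation.
\end{proof}

The three subroutines combine as follows.

\bigskip
\noindent\textbf{Algorithm} \texttt{CellDecomposition}

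\smallskip
\noindent INPUT: Polynomials $f_1,\dots,f_s\in\K[x_1,\dots,x_n]$ of degree at most $d$.

\noindent OUTPUT: An adapted partition of $\R^n$ into cells, with their homeomorphisms.
\begin{enumerate}
\item List the realizable sign conditions on $f_1,\dots,f_s$.
\item For each of them, apply \texttt{RegularPieces} to the polynomials required to vanish. Add the strict inequalities of the sign condition to every piece obtained.
\item Apply \texttt{Descent} to each piece, with $L=\{1,\dots,n\}$.
\item Convert the chains into quantifier-free formulas as in Proposition \ref{algdescent}, and discard empty sets.
\end{enumerate}

\begin{proof}{Proof of Theorem \ref{main}.}
By (F1) and Corollary \ref{pieces}, Step 2 produces an adapted partition of $\R^n$ into $s^n(n^nd)^{O(n^2)}$ regular pieces, of weight at most $w=s(n^nd)^{O(n)}$. By Corollary \ref{smoothcase}, Step 3 partitions each of them into at most $2^{O(n^3)}w^n$ cells. The total is $s^{2n}(n^nd)^{O(n^2)}$. The bounds on the complexity and on the formulas follow from Propositions \ref{algpieces} and \ref{algdescent}.
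\end{proof}

\begin{proof}{Proof of Theorem \ref{bounded}.}
Take the partition of Proposition \ref{short}. For each part $X$, apply Theorem \ref{main}, with $\K=\R$, to the polynomials in the formula for $X$, and keep the cells contained in $X$. The number and degrees of these polynomials are $d^{n^{O(1)}}$. So $X$ is partitioned into $d^{n^{O(1)}}$ cells, each with a formula of size $d^{n^{O(1)}}$.
\end{proof}

\end{document}
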